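# A subspace theorem for abelian integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Schmidt's subspace theorem from algebraic numbers to the periods of an arbitrary 1-motive over a number field. It follows that the irrationality exponent is 2 for every irrational Beta value at rational arguments, every irrational quotient of two such values, and every Chowla–Selberg gamma quotient. The same holds for E(k)/K(k) whenever k² ∈ (0,1) is rational. Linear forms in Beta values, π, logarithms of rationals and abelian integrals satisfy lower bounds with the best possible exponent.

## 1. Introduction

The irrationality exponent μ(ξ) of a real irrational ξ is the supremum of the ν for which |ξ−p/q| < q^{−ν} has infinitely many solutions. It is at least 2.

The pseudo-factorials of Bacher and Flajolet [BF] are governed by the period B(1/3,1/3) of the Fermat cubic. The authors' motivation was the still "fragmentary" understanding of polynomial continued fractions, elliptic functions and Diophantine approximation. We address the Diophantine question, for curves of every genus.

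### Best previous results

For algebraic numbers, the optimal results are Roth's theorem and Schmidt's subspace theorem [Sch]. For transcendental periods the following is known.

- OpenAI [O] proved μ(π)=2 by a new method of interpolation with separated weights.
- Liu, Jiang and Zhang [LJZ] proved μ(log q)=2 for positive rational q≠1. G. Chudnovsky [C1] obtained the optimal exponent for linear forms in 1 and such logarithms. In [C2] he gave upper bounds for logarithms of algebraic numbers.
- G. and D. Chudnovsky [CC] proved μ=2 for real periods of CM elliptic curves over ℚ. Quasi-periods and general algebraic multiples are explicitly outside their result.
- Cohen and Zudilin [CZ] used polynomial continued fractions to bound μ for twenty numbers attached to Chowla–Selberg quotients. These bounds exceed 2.

I know of no earlier optimal exponent for quasi-periods, for non-CM elliptic curves, or for simple abelian varieties of dimension greater than one.

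### New results

A *1-motive* M over a number field F is a homomorphism ℤ^s→G(F), ℓ↦p_ℓ, where G is an extension of an abelian variety A by a torus. Let A^♮ be the universal vector extension of A, and put

$$G^\natural=(G\times_AA^\natural)\times\mathbb G_a^s .$$

Fix a homomorphic lift ℓ↦p_ℓ^♮∈G^♮(F) whose last component is ℓ.

The de Rham cohomology of M is Ω(M)=(Lie G^♮)^*. For an embedding σ:F→ℂ, its homology Λ_σ is the group of γ∈Lie G^♮_σ with exp γ∈{p_ℓ^♮}. A ℤ-basis of Λ_σ is a ℂ-basis of Lie G^♮_σ. The *periods* are the numbers ⟨σa,γ⟩ with a∈Ω(M) and γ∈Λ_σ. They include all integrals of algebraic 1-forms on curves along closed paths or between algebraic points. See [HW].

Given ω_1,…,ω_r∈Ω(M), let P_σ⊂ℂ^r be the ℚ̄-span of the vectors

$$(\langle\sigma\omega_1,\gamma\rangle,\dots,\langle\sigma\omega_r,\gamma\rangle),\qquad \gamma\in\Lambda_\sigma .$$

We regard its elements as linear forms. We write ‖x‖=max_σ‖σx‖.

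**Theorem A.** *For each σ, let (L_{σ,k})_k be any ℚ̄-basis of P_σ, and let ε>0. With finitely many exceptions, the nonzero x∈O_F^r satisfying*

$$\prod_\sigma\prod_k|L_{\sigma,k}(\sigma x)|\le\|x\|^{-\varepsilon}$$

*lie in finitely many proper F-subspaces of F^r.*

For G=0 this is Schmidt's theorem, which the proof does not use.

Say that ξ∈ℂ^r has *period rank at most n* if there are M and ω_1,…,ω_r such that ξ∈P_σ and dim_ℚ̄ P_σ≤n for every σ.

**Theorem B.** *If ξ has period rank at most n, then for each ε>0 there is c>0 such that*

$$|x\cdot\xi|\ge c\,\|x\|^{1-n-\varepsilon}\qquad(x\in\mathbb Z^r,\ x\cdot\xi\ne0).$$

**Corollary C.** *Let ξ∈ℝ^r be a concatenation of blocks of the following kinds, each block multiplied by an arbitrary algebraic number.*

1. *A single number 1, π, B(x,y), ϖ or π/ϖ. Here x,y∈ℚ_{>0}, and ϖ is a nonzero period of a CM elliptic curve over ℚ̄.*
2. *The integrals over one closed path of a basis of H¹_dR of a smooth curve over ℚ. An example is (K(k),E(k)) with k²∈ℚ∩(0,1).*
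3. *(1, log q_1,…,log q_j), with q_i∈ℚ_{>0}.*

*If the entries of ξ are ℚ-linearly independent, then |x·ξ|≥c(ε)‖x‖^{1−r−ε} for all nonzero x∈ℤ^r.*

The exponent 1−r is best possible, by the box principle. Taking r=2 gives **μ=2** for the following numbers. Their irrationality is classical (Lindemann, Schneider, Chudnovsky).

- Every nonzero real algebraic multiple of π, B(x,y) or B(x,y)/π, where x,y,x+y∉ℤ. Examples are Γ(1/5)²/Γ(2/5), Γ(1/3)³/π² and Gauss's constant.
- Every nonzero real algebraic multiple of a Chowla–Selberg quotient, such as (Γ(1/3)/Γ(2/3))³. These quotients are algebraic multiples of ϖ²/π. This determines the exponents bounded in [CZ].
- E(k)/K(k) for k²∈ℚ∩(0,1), with or without complex multiplication.

Every irrational quotient of two Beta values at rational arguments also has exponent 2. This covers all irrational values, at rational x>0, of Brouncker's polynomial continued fraction

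$$x+\cfrac{1^2}{2x+\cfrac{3^2}{2x+\cdots}}=(x+1)\frac{B(\frac{x+3}4,\frac12)}{B(\frac{x+1}4,\frac12)} .$$

The constants are ineffective. For a single non-CM value K(k), Theorem B gives only μ≤3, and it says nothing about Γ(1/3) itself.

### Method

We estimate an interpolation determinant, in the sense of Laurent. From [O] we take the separated weights, the passage from a curve inequality to interpolation by a blow-up, and the truncation of logarithms. We prove all three in the form needed. The multiplicity estimates follow Philippon and Faltings, and the Schwarz lemma is that of Bombieri and Lang [BL].

Three ingredients are added here:

- an interpolation theorem for every 1-motive;
- an analytic estimate that treats an arbitrary subgroup of Λ_σ, extended to flags by convexity;
- a restriction-of-scalars argument, in the spirit of Bertrand and Masser, that permits algebraic coefficients at no cost.

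## 2. Reduction to rational cycles

The core of the paper is the following statement. Fix an embedding σ_0.

**Theorem D.** *Let n=dim Ω(M)≥1. For each σ, let γ_{σ,1},…,γ_{σ,n} be a basis of Λ_σ⊗ℚ. Let 𝔐⊂Ω(M) be a finitely generated subgroup, and let ε>0. There is a finite set 𝓔⊂Λ_{σ_0}∖{0} such that all but finitely many nonzero a∈𝔐 with*

$$\prod_\sigma\prod_k|\langle\sigma a,\gamma_{\sigma,k}\rangle|\le\|a\|^{-\varepsilon}\tag{1}$$

*satisfy ⟨σ_0a,γ⟩=0 for some γ∈𝓔.*

We use the subgroup theorem for 1-motives of Huber and Wüstholz [HW]:

> For M over ℚ̄ and γ∈Λ(M)⊗ℚ, there is an exact sequence 0→M_1→M→M_2→0, up to isogeny, such that γ comes from M_1 and the classes annihilating γ are exactly those pulled back from M_2.

**Proof of Theorem A.** We may assume that some ω_i is nonzero. Choose a finite Galois extension F′ of ℚ in ℂ, containing F, such that for each σ the period vectors and the L_{σ,k} have the same F′-span. Let e_1,…,e_f be a ℚ-basis of F′. On M^f put

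$$a(x)=\sum_j e_j\,\mathrm{pr}_j^*\Big(\sum_i x_i\omega_i\Big).$$

At any embedding above σ, pairing a(x) with a rational cycle of M^f gives a linear form in σx. The forms so obtained make up exactly the F′-span of the L_{σ,k}. This space has the ℚ-basis (e_jL_{σ,k}).

Let M′ be a quotient of M^f over ℚ̄, of least rank, from which all the a(x) are pulled back. It is defined over a number field containing F′. Apply the subgroup theorem to the conjugates of M′. By minimality, at no embedding is a nonzero rational cycle annihilated by all the a(x). So the forms e_jL_{σ,k} correspond to a basis of the rational homology of M′.

For these bases, the product in (1) is a constant times a positive integral power of the product in Theorem A. Since ‖a(x)‖≪‖x‖, Theorem D applies with ε/2. Each relation ⟨σ_0a(x),γ⟩=0 defines a proper subspace of F^r.

Finitely many values of a(x) remain. For each of them the product is constant. Either this bounds ‖x‖, or one of the L_{σ,k}(σx) vanishes. ∎

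**Proof of Theorem B.** We use induction on r. The cases r=1 and ξ=0 are trivial. Otherwise, complete ξ to a basis of each P_σ. If |x·ξ|≤‖x‖^{1−n−ε}, the product in Theorem A is O(‖x‖^{−ε}). So all but finitely many such x lie in finitely many sublattices of ℤ^r of smaller rank.

Expressing x in a basis of such a sublattice replaces ω, ξ and P_σ by their images under one integer matrix. The period rank remains at most n, and the induction hypothesis applies. ∎

**Proof of Corollary C.** Multiplication by an algebraic scalar does not increase period rank. By taking direct sums, period rank is subadditive under concatenation. So it suffices to show that each block has period rank at most its length.

For 1 and π, use [ℤ→0] and 𝔾_m. For blocks of kind 2, use the generalized Jacobian. For kind 3, use [ℤ→𝔾_m^j] with 1↦(q_1,…,q_j).

Let 0<a,b<N with a+b≠N. The form X^{a−1}Y^{b−N}dX on X^N+Y^N=1 is of the second kind and defined over ℚ. Its periods span ℚ̄·B(a/N,b/N) [Gr, Appendix]. Every other Beta value is an algebraic multiple of one of these, of 1, or of π.

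All conjugates of a CM elliptic curve are isogenous. The periods of its holomorphic class span ℚ̄ϖ. By Legendre's relation, those of the other eigenclass of the complex multiplication span ℚ̄π/ϖ. Both statements therefore hold at every embedding. ∎

The rest of the paper proves Theorem D. We may enlarge F and assume γ_{σ,k}∈Λ_σ.

## 3. Set-up

### The compactification

We may assume that the torus is 𝔾_m^τ. With g=dim G we have n=2g−τ+s.

Choose a divisor D on A, in a symmetric very ample class, that contains the image of no p_ℓ. A hyperplane section whose coefficients are linearly independent over the original field has this property. If A=0, take D=0.

Let Ḡ be the usual compactification of G as a (ℙ¹)^τ-bundle over A. Let D_1 be the pull-back of D, let D_2=Ḡ∖G, and put E_S=D_1+SD_2. We use the following standard facts [Se, CL].

**(G1)** G acts on Ḡ, and E_1 is ample. The map [2] extends to a finite flat map of degree 2^{2g−τ}, with [2]^*D_1∼4D_1 and [2]^*D_2=2D_2. So for S a power of 2 we have [S]^*E_S∼S²E_1, the divisor E_S is ample, and (E_S^g)=S^τ(E_1^g).

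**(G2)** The heights of p_ℓ relative to D_1 and D_2 are O(1+|ℓ|²) and O(1+|ℓ|), respectively.

**(G3)** Fix continuous metrics at each σ. On Lie G_σ, the bundle exp^*O(D_1) has a holomorphic frame of logarithmic norm O(1+|z|²). The canonical section of O(D_2) has logarithmic norm O(1+|z|) at exp z.

Let ϑ(z) be the theta function that expresses the canonical section of O(D_1) in this frame.

### Primitives

The open set G°=G∖D_1 is affine and contains every p_ℓ. A section of A^♮→A over A∖D induces a torus-equivariant section ψ:G°→G^♮. We normalize it by ψ(0)=0.

Let V be the vector group ker(G^♮→G), identified with its Lie algebra. A bar denotes projection to G or Lie G. Put v(x)=x−ψ(x̄)∈V.

For a∈Ω(M), the form φ_a=ψ^*a is closed. Let I_{a,ℓ} be its formal primitive at p_ℓ with value −a(v(p_ℓ^♮)). It is linear in a.

Over ℂ, define f_a(z)=a(z̃−v(exp z̃)), where z̃∈Lie G^♮ is any lift of z∈Lie G. This is a meromorphic primitive of exp^*φ_a, and ϑ^{c_1}f_a is entire for a fixed integer c_1. The definitions give

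$$f_a(z+\bar\gamma)=f_a(z)+\langle a,\gamma\rangle\quad\text{if }\exp\gamma=0,\tag{2}$$

$$I_{a,\ell}(\exp z)=f_a(z)-\langle a,\gamma\rangle\quad\text{near }z=\bar\gamma,\text{ if }\exp\gamma=p_\ell^\natural,\tag{3}$$

$$I_{a,\ell}(p_\ell+y)=I_{a,0}(y)-a\big(v(p_\ell^\natural+\psi(y))\big).\tag{4}$$

### Parameters

Fix δ,ν>0 and put θ_h=e^{−(n−h)δ} for 0≤h≤n. Then choose, in this order:

1. a small rational η>0, and a rational θ with θ_0e^{−η}<θ<θ_0;
2. a large integer m, and the power S of 2 with e^{δm}/2<S≤e^{δm};
3. large integers w_1<…<w_m, and classes a_1,…,a_m;
4. a large and sufficiently divisible integer H.

Put

$$T=\eta H,\qquad \alpha=T/S^2,\qquad d=H/w_1,\qquad w\beta=\textstyle\sum_i w_i\beta_i .$$

Constants written c, c_i or O(·) are independent of choices 1–4. Constants written C may also depend on choices 1 and 2. We take w_1 so large that C^d≤e^T for each of the finitely many C that occur.

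### The jet map

Consider the following space of functions on G°×𝔸^m:

$$\mathcal P(\alpha,H)=H^0(\bar G,\alpha E_S)\otimes\operatorname{span}\{X^\beta: w\beta\le H\}.$$

For ℓ∈{0,…,S−1}^s, the *centre* ℓ is the point over p_ℓ with X_i=I_{a_i,ℓ}(p_ℓ).

Fix local parameters t_1,…,t_g of G at 0, and translate them to p_ℓ. Together with u_i=X_i−I_{a_i,ℓ}, they are formal coordinates at the centre. Give the monomial t^κu^β the *weight*

$$|\kappa|/T+w\beta/(\theta H).$$

The *jet map* sends a function to its Taylor coefficients of weight less than 1 at all the centres. As H→∞, the number of these coefficients is

$$N\sim\frac{\alpha^gS^{n+\tau}(\theta H)^m}{(m+g)!\,w_1\cdots w_m}.\tag{5}$$

## 4. Interpolation

In this section we work over ℂ, through σ_0.

**Proposition 1.** *For m large there are a constant C≥1 and a finite set 𝓔⊂Λ∖{0}, both independent of choices 3 and 4, with the following property. Suppose that w_i>Cw_1⋯w_{i−1} for all i, and that ⟨a_i,γ⟩≠0 for all i and all γ∈𝓔. Then the jet map on 𝒫(α,H) is surjective.*

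If two indices ℓ≠ℓ′ have p_ℓ=p_{ℓ′}, then p^♮_{ℓ−ℓ′}∈V is a nonzero element of Λ. Put these elements in 𝓔. Then two centres over the same point of G differ in every coordinate X_i.

Choose a rational ε_1>0 with (1+3ε_1)θ<θ_0. For an irreducible curve Y⊂G°×𝔸^m with smooth completion Ỹ, define

$$\deg Y=\frac{\eta}{S^2}(E_S\cdot\tilde Y)+\sum_{p\in\tilde Y}\max\Big(0,\max_i\frac{-\operatorname{ord}_pX_i}{w_i}\Big),$$

$$\operatorname{mult}Y=\sum_{p\text{ over a centre}}\min\Big(\eta\min_j\operatorname{ord}_pt_j,\ \theta\min_i\frac{\operatorname{ord}_pu_i}{w_i}\Big).$$

**Lemma 2.** *For suitable C and 𝓔, every such curve satisfies deg Y≥(1+ε_1) mult Y.*

*Proof.* Suppose that Y violates the inequality. Put q=g+m.

**Step 1: vector fields.** Take a basis of the invariant vector fields of G whose first τ members are the standard fields of the torus. Lift each field ∂ to ∂+Σφ_{a_i}(∂)∂/∂X_i. Call the lifts ∂_1,…,∂_g, and put ∂_{g+i}=∂/∂X_i.

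These q fields commute, and the first g annihilate every u_i. The dual coframe consists of invariant forms dz_j and the forms dX_i−φ_{a_i}.

The functions φ_a(∂) come from A∖D, and they are constant when ∂ is toric. So no field increases pole orders along D_2. Only ∂_{τ+1},…,∂_g increase pole orders along D_1, each by at most a fixed integer c_2.

Fix an integer c_0≥max(1, 4τ, 2 deg_D A). Put α′=α/(1+c_0c_2q) and

$$k_j=c_0S\alpha'\ \ (j\le\tau),\qquad k_j=c_0\alpha'\ \ (\tau<j\le g),\qquad k_{g+i}=\frac{\varepsilon_1\theta H}{qw_i}.$$

Call Σκ_j/k_j the *order* of ∂^κ.

**Step 2: an auxiliary function.** We seek a nonzero P∈𝒫(α′,H) with no terms of weight less than 1+3ε_1 at any centre. For large H, the ratio of conditions to unknowns is at most

$$c\,q^gS^n\big((1+3\varepsilon_1)\theta\big)^m.$$

Since S^n≤θ_0^{−m}, this is less than 1 for large m. So P exists.

Every derivative of P of order at most q lies in 𝒫(α,H). Such a derivative lowers weights by at most qc_0/S+ε_1, which is at most 2ε_1 for large m. If it were nonzero on Y, it would have at least (1+ε_1)H mult Y zeros and at most H deg Y poles on Ỹ. Hence all these derivatives vanish on Y.

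Let 𝔞_h be the ideal generated by the derivatives of P of order at most h. For h=0,…,q, choose nested irreducible components of V(𝔞_h) containing Y. Two consecutive ones coincide. We obtain a proper subvariety Z⊃Y that is a component of both V(𝔞_h) and V(𝔞_{h+1}).

Let B⊂Ḡ be the closure of the projection of Z. Put b=dim B and deg B=(E_S^b·B).

**Step 3: two multiplicity estimates.** Let 𝔩 be the length of O/𝔞_h at the generic point of Z.

Call J⊂{1,…,q} *transversal* if the ∂_j with j∈J form a basis of the normal space of Z at a general point. At a general point of Z the scheme V(𝔞_h) is Cohen–Macaulay. So 𝔩 is also the length of its intersection with the analytic leaf of these commuting fields. In flow coordinates on the leaf, no generator of 𝔞_h has a term of order at most 1. Thus

$$\mathfrak l\ge\frac1{q!}\prod_{j\in J}k_j .$$

Call I⊂{1,…,m} a *cobasis* if the X_i with i∉I form a transcendence basis of ℂ(Z) over ℂ(B). The generators of 𝔞_h are sections of the ample bundle O(αE_S)⊠O(H/w_1,…,H/w_m) on Ḡ×(ℙ¹)^m.

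Cut successively by codim Z general linear combinations of the generators, keeping at each stage only the components that contain Z. The resulting cycle contains the closure of Z with multiplicity at least 𝔩. Now intersect with E_S^b and with the point classes of the factors ℙ¹ indexed by i∉I. These classes are nef, so

$$\mathfrak l\,\deg B\le q!\,(E_S^g)\,\alpha^{g-b}\prod_{i\in I}\frac H{w_i}.$$

Since |J|=g−b+|I|, the powers of H cancel. For every cobasis I and every transversal J, we get

$$\deg B\cdot\prod_{i\in I}w_i\le C\prod_{i:\,g+i\in J}w_i.\tag{6}$$

This defines the constant C of the proposition.

**Step 4: the shape of Z.** Let I be a cobasis. Choose b of the dz_j that are independent on B. Together with the dX_i−φ_{a_i} for i∉I, they form a basis of the differentials of ℂ(Z). The complementary index set J is transversal, and {i : g+i∈J}=I. So (6) gives deg B≤C.

It also shows that the products ∏w_i over two cobases differ by a factor at most C. By the separation of the weights, the cobasis I is unique. Hence each X_i with i∈I is algebraic over ℂ(B).

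For i∈I, the restriction of dX_i−φ_{a_i} to Z is therefore a combination of the chosen dz_j. If it were nonzero, it could replace one of them in the basis. Then (6) would give w_i≤C, which is false. Therefore

$$dX_i=\varphi_{a_i}\ \text{ on }Z\qquad(i\in I).\tag{7}$$

**Step 5: I is not empty.** Otherwise Z=(B∩G°)×𝔸^m. Let f≠0 be the coefficient in P of a monomial X^β of maximal total degree. All invariant derivatives of f of order at most 1 vanish on B∩G°.

Decompose f=Σf_χ into eigenfunctions of the torus. The pole bound along D_2 gives |χ|_∞≤Sα′. By Lagrange interpolation, a polynomial in the toric fields of order at most 2τ/c_0≤1/2 extracts a nonzero f_χ. So f_χ has multiplicity greater than c_0α′/2 at a point of G°.

The divisor of f_χ on G is the pull-back of D′−α′D, where D′ is effective and numerically equivalent to α′D. The multiplicities of D′ are at most α′deg_D A. This contradicts the choice of c_0. (If A=0, then f_χ has no zeros at all.)

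**Step 6: B is a point.** Suppose b>0. The differences of points of B∩G generate a nonzero connected algebraic subgroup G_B. The sum map (Z^{sm})^g→G is dominant onto a coset of G_B. It therefore maps H_1((Z^{sm})^g,ℚ) onto H_1(G_B,ℚ). By (7), for i∈I the class a_i annihilates H_1(G_B,ℤ), which is a nonzero subgroup of Λ.

Since deg B≤C, the varieties B lie in finitely many algebraic families, and deg G_B is bounded. The connected subgroups of bounded degree form a constructible subset of a Chow variety. This subset is countable, because such a subgroup is determined by its period lattice. Hence it is finite.

Put one nonzero period of each of these subgroups in 𝓔. The hypothesis on a_i then excludes b>0.

**Step 7: conclusion.** Now Y lies in a fibre 𝔸^m, and by (7) some X_i is constant on Y. So Y meets only one centre. Take j with X_j nonconstant on Y. On Y, the function u_j is X_j minus a constant. Comparing its zeros with its poles gives mult Y≤θ deg Y. Since (1+ε_1)θ<1, this contradicts our assumption. ∎

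**Proof of Proposition 1.** Fix a large and divisible H_0. The space 𝒫(ηH_0/S²,H_0) embeds G°×𝔸^m in a projective space. Let W be the closure of the image.

Let 𝓘 be the ideal sheaf that is trivial away from the centres and is generated formally at each centre by the t_j^{ηH_0} and the u_i^{θH_0/w_i}. Blow up 𝓘, with exceptional divisor E. Let L be the pull-back of O_W(1).

On the strict transform of a curve Y as above, L has degree H_0 deg Y and E has degree H_0 mult Y. Every other curve either misses E or is contracted, and −E is relatively ample. So L−(1+ε_1)E is nef by Lemma 2. Since L−xE is ample for small x>0, the divisor L−E is ample.

For large k, the direct image of O(−kE) is 𝓘^k [La, Lemma 5.4.24]. Serre vanishing then gives H¹(W,𝓘^k(k))=0. Thus H⁰(W,O(k)) maps onto O/𝓘^k.

For large k these sections are polynomials of degree k in the coordinates of the embedding. So they belong to 𝒫(α,H) with H=kH_0. Finally, the elements of 𝓘^k have only terms of weight at least 1. ∎

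## 5. The determinant and its lower bound

Fix a normal projective model 𝒳 of Ḡ over O_F to which O(D_1) and O(D_2) extend as line bundles. This defines norms at the finite places.

**Lemma 3.** *H⁰(Ḡ,αE_S) has a basis of integral sections whose archimedean sup norms are at most e^{cT}.*

*Proof.* Iterating the isomorphisms in (G1) gives [S]^*O(αE_S)≅O(TE_1). Summing geometric series shows that this isomorphism changes v-adic norms by a factor at most e^{c_vT}, where c_v=0 for almost all v.

The section ring of E_1 is finitely generated. So H⁰(TE_1) is spanned by monomials in fixed generators, and these satisfy bounds of the same form. Their traces under the finite flat map [S] span H⁰(αE_S). Taking a trace costs at most a factor deg[S]≤e^T, and only at archimedean places. Multiplying by the T-th power of a fixed integer makes the traces integral. ∎

Assume the hypotheses of Proposition 1, with a_i∈𝔐. Among the functions fX^β∈𝒫(α,H), with f in this basis, choose N whose jets are independent.

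Keep these N columns fixed, and let Δ be the determinant of the jet matrix, regarded as a polynomial function on Ω(M)^m. It is defined over F, and Δ(a)≠0 at our tuple a=(a_1,…,a_m).

The entry in column fX^{β′} and row (ℓ,κ,β) is zero or homogeneous of degree β′_i−β_i in the i-th class. So Δ is homogeneous in each class. As H→∞, the mean of wβ/H over the rows tends to θm/(m+g+1). For large m, therefore,

$$\mathfrak d:=\sum_iw_i\deg_{a_i}\Delta\le NH\big(1-\theta_0+O(\eta)\big).\tag{8}$$

We shall use two kinds of triangular operation on the jets at a centre.

- Multiplication by a unit power series multiplies Δ by its constant term, once for each row at that centre.
- A change of the parameters t tangent to the identity leaves Δ unchanged. So does a substitution u_i↦u_i+h_i(t), if all terms of h_i have weight at least that of u_i.

Let **1** be the canonical section of O(αE_S). At each place v put

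$$\|\Delta\|_v=|\Delta|_v\prod_{\text{rows }(\ell,\kappa,\beta)}\|\mathbf 1(p_\ell)\|_v .$$

**Proposition 4.** *We have Σ_σ log‖Δ(a)‖_σ≥−cηNH.*

*Proof.* By (G2), the height of each p_ℓ relative to αE_S is O(T). By the product formula, it suffices to bound the total contribution of the finite places above by cNT.

Let y(t)∈G°(F[[t]]) be the formal point with parameters t. We claim that there is a fixed integer N_0 with the following property: for every x∈Ḡ(F) and every finite v, the point x+y(N_0t) extends to an O_v[[t]]-point of 𝒳.

To see this, cover 𝒳 by finitely many affine charts 𝒰. Let h be one of finitely many generators of O(𝒰). Then h(x+y) is a quotient of regular functions on 𝒰_F×G°, with denominator equal to 1 on 𝒰_F×{0}. Eisenstein's theorem on algebraic power series, applied to the coordinates of y(t), now gives N_0.

By the claim, and the first operation above, we may compute ‖Δ‖_v with each basis function f replaced by a series of Gauss norm at most 1 on |t|≤|N_0|_v.

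Next consider (4). The last term is a rational function of y, regular at 0. It has a denominator Q_ℓ∈O(G°), independent of a, with Q_ℓ(0)=1. Multiply the jets at centre ℓ by Q_ℓ^d. This clears these denominators, since the columns have total degree at most d in X.

By the second operation, we may also truncate I_{a_i,0} to degrees less than T_i=⌈ηw_i/θ⌉. The coefficients of φ_a are algebraic power series, and a lies in the fixed group 𝔐. After enlarging N_0, the truncated series therefore has Gauss norm at most c_v/|lcm(1,…,T_i)|_v, where c_v=1 for almost all v.

So every entry in column fX^β has absolute value at most

$$|N_0|_v^{-T}\;C_v^{\,d}\;\prod_i|\operatorname{lcm}(1,\dots,T_i)|_v^{-\beta_i}.$$

Here the C_v are independent of choices 3 and 4, and equal 1 for almost all v. Now log lcm(1,…,k)≤2k, and Σβ_iT_i≤T/θ+d. Summing over the finite places and the columns gives cNT. ∎

## 6. The archimedean estimate

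Fix σ and drop it from the notation. Let 0≤h<n.

**Proposition 5.** *Suppose that b_1,…,b_m∈Ω(M)⊗ℂ satisfy |⟨b_i,γ_k⟩|≤e^{−νw_i} for k≤h, and |⟨b_i,γ_k⟩|≤1 for k>h. Then*

$$\log\|\Delta(b)\|\le NH\big(-\nu(\theta_h-\theta_0)+O(\eta)\big).$$

*Proof.* Let Γ=ℤγ_1+…+ℤγ_h. Write b_i=b_i′+b_i″, where b_i′ annihilates Γ, ‖b_i′‖≤c and ‖b_i″‖≤ce^{−νw_i}. Put

$$R=Se^{\eta m},\qquad \rho=\theta e^{h\delta-(2n+1)\eta}=\theta_h+O(\eta).$$

Note that ρ<1.

Give the span of the N columns the Hermitian norm for which they are orthonormal. For P in this span, let P_β=∂_X^βP/β!. For γ∈Λ, define an entire function on Lie G by

$$\Phi_{\gamma,\beta}(z)=\vartheta(z)^{\alpha+c_1d}\,P_\beta\Big(\exp z,\ \big(f_{b_i'}(z)-\langle b_i',\gamma\rangle\big)_i\Big).$$

**This function depends only on γ modulo Γ.** The gain comes from this fact.

For each centre choose γ^ℓ∈Λ with exp γ^ℓ=p_ℓ^♮ and |γ^ℓ|≤cS. If ‖P‖=1, then Lemma 3 and (G3) give

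$$\log|\Phi_{\gamma^\ell,\beta}(z)|\le c\,\alpha(S+|z|)^2\qquad(|z|\le3R).\tag{9}$$

Factors C^d, and factors polynomial in H, have been absorbed into e^{cT}.

**Step 1: a subspace of small codimension.** The period lattice of G has rank 2g−τ. Complete it to a full lattice Λ′ in Lie G by adding a group Λ″ of rank τ.

Let c_3 and c_4 be large constants. Impose on P the following linear conditions: whenever |γ|≤c_3R and wβ≤ρH, the function Φ_{γ,β} vanishes to order c_4α at every point of Λ″ of norm at most c_3R.

There are O(R^{n−h}) classes of γ modulo Γ. There are O(R^τ) points, and O(α^g) conditions at each point. The number of β is asymptotic to (ρH)^m/(m!∏w_i). By (5), the number of conditions divided by N is at most

$$c\,(m+g)^g\Big(\frac\rho\theta\Big)^m\frac{R^{n+\tau-h}}{S^{n+\tau}}\le c\,(m+g)^ge^{-\eta m}\le\eta$$

for large m. Call P *good* if it satisfies these conditions.

**Step 2: good functions are very small.** Let P be good with ‖P‖=1, and let wβ≤ρH. By (2), translating Φ_{γ,β} by a period of G changes the index γ by that period, up to a nowhere vanishing factor. So, for c_3 large, Φ=Φ_{γ^ℓ,β} vanishes to order c_4α at every point of Λ′ of norm at most 2R.

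If g=0 this says Φ=0. Suppose g>0 and |z_0|≤R. Apply Lelong's inequality in disjoint balls of fixed radius around the lattice points. It shows that the divisor of Φ has volume at least c_5c_4αR^{2g} in the ball B(z_0,R), where c_5>0 depends only on Λ′. Jensen's formula on B(z_0,2R) then gives

$$\log|\Phi(z_0)|\le\max_{|z|\le3R}\log|\Phi(z)|-c_6c_4\,\alpha R^2,$$

where c_6>0 depends only on Λ′.

Choose c_4 large in terms of the constant in (9). For large m we obtain

$$\log|\Phi(z_0)|\le-\alpha R^2=-\eta e^{2\eta m}H\le-\nu H.\tag{10}$$

**Step 3: the determinant.** Put g_i=f_{b_i″}−⟨b_i″,γ^ℓ⟩. By Taylor's formula,

$$\begin{aligned}\Psi_\ell(z,u)&:=\vartheta^{\alpha+2c_1d}\,P\Big(\exp z,\ \big(f_{b_i}(z)-\langle b_i,\gamma^\ell\rangle+u_i\big)_i\Big)\\&=\sum_\beta\Phi_{\gamma^\ell,\beta}(z)\ \vartheta^{c_1d}\prod_i(u_i+g_i)^{\beta_i}.\end{aligned}$$

Use linear coordinates z with dz_j=dt_j at 0. By (3), (G3) and the triangular operations, ‖Δ(b)‖ is at most e^{cNT} times the absolute value of the determinant formed from the Taylor coefficients of the Ψ_ℓ at (γ̄^ℓ,0).

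Consider the polydisc about this point with radii 1 in z and e^{−νw_i} in u_i. For large m we have |z|≤R on it. Also |ϑ^{c_1}(u_i+g_i)|≤Ce^{−νw_i} there. So, for ‖P‖=1, (9) gives |Ψ_ℓ|≤e^{cT}.

If P is also good, use (10) for the terms with wβ≤ρH and (9) for the others. This gives |Ψ_ℓ|≤e^{cT−νρH}.

By Cauchy's inequality, a coefficient of weight less than 1 is at most e^{νθH} sup|Ψ_ℓ|. Now compute the determinant in an orthonormal basis containing at least (1−η)N good vectors:

$$\log\|\Delta(b)\|\le\log N!+cNT+\nu NH\big(\theta-(1-\eta)\rho\big).$$

Since log N!=o(NH), the proposition follows. ∎

## 7. Proof of Theorem D

Suppose the theorem is false. As Λ_{σ_0} is countable, there is a sequence of distinct solutions a of (1) such that each nonzero γ∈Λ_{σ_0} is annihilated by only finitely many terms. Put w(a)=⌈log‖a‖⌉, which tends to infinity.

The numbers log|⟨σa,γ_{σ,k}⟩|/w(a) are bounded above. Truncate them below at a large negative constant, pass to a convergent subsequence, and increase the limits slightly. We obtain real numbers λ_{σ,k} such that, along the subsequence,

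$$|\langle\sigma a,\gamma_{\sigma,k}\rangle|\le e^{\lambda_{\sigma,k}w(a)},\qquad\sum_{\sigma,k}\lambda_{\sigma,k}<0 .$$

Reorder each basis so that λ_{σ,1}≤…≤λ_{σ,n}. The product ∏_σ‖σa‖ is bounded below by a positive constant on 𝔐∖{0}. Hence

$$\sum_\sigma\lambda_{\sigma,n}\ge0.\tag{11}$$

Fix ν>max_σ(λ_{σ,n}−λ_{σ,1}). Since θ_k−θ_{k−1}=δ+O(δ²) as δ→0, we can fix δ>0 such that

$$\Sigma:=\sum_{\sigma,k}\lambda_{\sigma,k}(\theta_k-\theta_{k-1})<0 .$$

Let η be small, and make choices 1 and 2. These determine 𝓔 and the constants C. Choose a_1,…,a_m from the sequence, with w_i=w(a_i), so that w_1 is large and Proposition 1 applies. Then choose H and form Δ.

For each σ and each x∈ℝ^n, put

$$\Theta_\sigma(x)=\max\big\{\log\|\Delta(b)\|_\sigma:\ |\langle b_i,\gamma_{\sigma,k}\rangle|\le e^{x_kw_i}\text{ for all }i,k\big\}.$$

By Hadamard's three-circles theorem, Θ_σ is convex. By homogeneity, adding a real number y to every x_k adds y𝔡 to Θ_σ.

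Let **e**_h be the vector with h ones followed by n−h zeros. Then

$$\lambda_\sigma-\lambda_{\sigma,n}\mathbf e_n=\sum_{h=1}^{n-1}\frac{\lambda_{\sigma,h+1}-\lambda_{\sigma,h}}{\nu}\,(-\nu\mathbf e_h).$$

This is a convex combination of the points −ν**e**_h for 0≤h<n, with the remaining weight on **e**_0=0. Proposition 5 bounds Θ_σ at each of these points. Therefore

$$\log\|\Delta(a)\|_\sigma\le\lambda_{\sigma,n}\mathfrak d-NH\sum_{h=1}^{n-1}(\lambda_{\sigma,h+1}-\lambda_{\sigma,h})(\theta_h-\theta_0)+O(\eta NH).$$

Sum over σ, and use (8) and (11). Since θ_n=1, summation by parts gives

$$\sum_\sigma\log\|\Delta(a)\|_\sigma\le NH\big(\Sigma+O(\eta)\big).$$

Proposition 4 now gives Σ≥−cη. But Σ<0, and neither Σ nor c depends on η. For small η this is a contradiction. This proves Theorem D, and with it Theorems A and B and Corollary C. ∎

## References

[BF] R. Bacher, P. Flajolet, *Pseudo-factorials, elliptic functions, and continued fractions*, Ramanujan J. 21 (2010).

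[BL] E. Bombieri, S. Lang, *Analytic subgroups of group varieties*, Invent. Math. 11 (1970).

[C1] G. V. Chudnovsky, *Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent*, arXiv:2611.30820.

[C2] G. V. Chudnovsky, *Logarithms of algebraic numbers: the irrationality exponent and the rank of conjugate ratios*, arXiv:2611.35134.

[CC] G. V. Chudnovsky, D. V. Chudnovsky, *Irrationality exponents of real CM elliptic periods and powers of the lemniscate period*, arXiv:2610.31112.

[CL] A. Chambert-Loir, *Points de petite hauteur sur les variétés semi-abéliennes*, Ann. Sci. École Norm. Sup. 33 (2000).

[CZ] H. Cohen, W. Zudilin, *Continued fractions and irrationality measures for Chowla–Selberg gamma quotients*, arXiv:2510.00215.

[Gr] B. Gross, *On the periods of abelian integrals and a formula of Chowla and Selberg*, with an appendix by D. Rohrlich, Invent. Math. 45 (1978).

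[HW] A. Huber, G. Wüstholz, *Transcendence and Linear Relations of 1-Periods*, Cambridge University Press, 2022; arXiv:1805.10104.

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[LJZ] J. Liu, K. Jiang, P. Zhang, *Irrationality exponents of logarithms of positive rational numbers*, arXiv:2610.10192.

[O] OpenAI, *The irrationality exponent of π is 2*, preprint, September 2026, github.com/openai/math.

[Sch] W. M. Schmidt, *Diophantine Approximation*, Lecture Notes in Math. 785, Springer, 1980.

[Se] J.-P. Serre, *Quelques propriétés des groupes algébriques commutatifs*, Astérisque 69–70 (1979).
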